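# Running Time Lower Bounds for Finding Stationary Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to find an $\epsilon$-stationary point of a smooth non-convex function when the algorithm receives a formula for the function instead of an oracle. Let the derivatives of orders $1,\dots,p$ be Lipschitz, and allow any polynomial dependence on the size of the formula. Assuming the strong exponential time hypothesis, indistinguishability obfuscation and injective pseudorandom generators, we prove lower bounds of $\epsilon^{-2+o(1)}$ for $p=1$, $\epsilon^{-3/2+o(1)}$ for $p=2$, and $\epsilon^{-4/3+o(1)}$ for every $p\ge3$. Gradient descent, cubic-regularized Newton's method and a cutting plane method attain these exponents. The last bound holds already for explicit quartic polynomials of bilinear least squares form. In particular, for $p\ge4$ no algorithm realizes the optimal oracle rate $\epsilon^{-(p+1)/p}$ in running time.

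## 1 Introduction

Let $f:\mathbb R^d\to\mathbb R$ be smooth and bounded below, and consider the task of finding a point $x$ with
$$\|\nabla f(x)\|\le\epsilon .$$
Carmon, Duchi, Hinder and Sidford [8] settled the oracle complexity of this task. When the $p$th derivative of $f$ is Lipschitz, order $\epsilon^{-(p+1)/p}$ derivative queries are necessary, and $p$th order regularization [4] uses no more.

Query counts can misjudge running time in both directions. First, a real algorithm sees the program that computes $f$. The difficulty of the instances in [8] lies in a hidden rotation, which such a program would reveal. Query bounds therefore leave open that some method reads the formula and beats gradient descent.

Second, computation between queries is free in the oracle model. A step of $p$th order regularization requires an approximate stationary point of a non-convex polynomial model, an obstacle already noted in [8]. Efficient implementations are known for $p\le2$, and Hinder [13] reaches $\epsilon^{-4/3}$, computation included, for $p=3$. We know of no better exponent with polynomial dependence on $d$, for any $p$. Hollender and Zampetakis [14] list the computational complexity of higher-order methods as an open question.

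We determine the exponent of the running time for every $p$, under complexity assumptions.

### 1.1 Related lower bounds

Oracle lower bounds now cover first-order methods under higher-order smoothness [9, 23, 24, 25] and low-dimensional problems [7, 14, 22]. They do not constrain an algorithm that reads a description of $f$.

For explicit functions, the closest results are completeness theorems. Finding KKT points in a box is CLS-complete [12], and finding unconstrained stationary points is PLS-complete [14]. These theorems concern exponentially small $\epsilon$ and do not identify an exponent. Their instances are two-dimensional, where $O(1/\epsilon)$ evaluations suffice [14]. Deciding whether a cubic polynomial has a critical point is NP-hard [2], whereas in our problem a solution always exists.

Cryptographic hardness of local search goes back to [5, 15], through the sink-of-verifiable-line problem [1, 5] and its relaxed form [10]. Ephraim et al. [11] construct lines whose sequential hardness nearly equals their length. We start from the same problem. Our task is to turn a line into a smooth function, and then into a quartic polynomial, with no loss in the exponent.

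### 1.2 The need for complexity assumptions

If P = NP, a stationary point can be found in time polynomial in the input size and $\log(1/\epsilon)$. An unconditional lower bound would thus separate P from NP.

We use two assumptions. The first says that iterating a Boolean circuit $T$ times cannot in general be sped up by a power of $T$. It follows from the randomized strong exponential time hypothesis (SETH) [16], and it is necessary for our result (Corollary 1). The second is the existence of indistinguishability obfuscation and injective pseudorandom generators. Both enter only through Proposition 1; the reduction from lines to smooth functions is unconditional.

### 1.3 Our contributions

Theorems 1 and 2 give the third column of the following table, which lists exponents of $1/\epsilon$.

| Smoothness order | Queries [4, 8] | Time lower bound | Matching method |
|---|---|---|---|
| $p=1$ | $2$ | $2$ | gradient descent |
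| $p=2$ | $3/2$ | $3/2$ | cubic regularization [19] |
| $p=3$ | $4/3$ | $4/3$ | cutting planes [13] |
| $p\ge4$ | $(p+1)/p$ | $4/3$ | cutting planes [13] |

Under our assumptions, this has three consequences.

- Gradient descent and cubic regularization have optimal exponents among all algorithms, including those that inspect the source code of $f$.
- Smoothness beyond third order saves queries but does not improve the exponent of the running time. For $p\ge4$, the steps of $p$th order regularization cannot be computed in time $\mathrm{poly}(d)\,\epsilon^{-o(1)}$.
- The exponent $4/3$ is forced already by sums of squares of bi-affine functions. One fourth-order query determines such a function completely, so its difficulty is purely computational.

### 1.4 Our approach and paper organization

A zero-chain [8] spends one coordinate on each of its $T$ steps. We cannot afford this, since algorithms may take time polynomial in the dimension. We instead store a few checkpoints of a length-$T$ computation in reusable registers, arranged in levels of different spatial scale.

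Section 2 fixes the model, and Section 3 describes lines and the scaling. In Section 4 we define the hard function through the expected payoff of a randomized scan of the registers, and prove the bounds for $p\le2$. The scan uses little memory, so its payoff solves a small linear system. In Section 5 we make this system affine in the variables and well conditioned everywhere. Its least squares form is the hard quartic. Appendix A contains the cryptographic argument.

**Notation.** Norms are Euclidean or the induced operator norms. We write $[n]=\{1,\dots,n\}$, apply $\operatorname{sign}$ coordinatewise with $\operatorname{sign}(0)=1$, and identify bits with signs.

## 2 Preliminaries

### 2.1 Function classes

An *explicit* function is given by a circuit with gates $+,\times,\max$ and rational constants that computes $f$ and its derivatives up to order $p$. Its size $|f|$ is the bit length of the circuit plus its formal degree, so evaluation at rational points takes polynomial time.

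**Definition 1.** The class $\mathcal F_{1:p}$ consists of the explicit functions, in any dimension, with $f(0)-\inf f\le1$ and $1$-Lipschitz derivatives of orders $1,\dots,p$.

The class $\mathcal Q$ consists of the polynomials
$$f(y,u)=\sum_i\lambda_i\,r_i(y,u)^2,\qquad\lambda_i\ge0,$$
where each $r_i$ is affine in $y$ and affine in $u$, and the absolute values of the coefficients of $f$ sum to at most $1$. The input lists the $\lambda_i$ and the coefficients of the $r_i$.

### 2.2 Complexity measure

The *time exponent* $\gamma(\mathcal F)$ is the infimum of all $\gamma>0$ with the following property. For some constant $c$, a randomized algorithm given any $f\in\mathcal F$ and $\epsilon\in(0,1)$ runs in time $O(|f|^c\epsilon^{-\gamma})$ and returns an $\epsilon$-stationary point with probability at least $1/2$.

Time refers to a standard random access machine. The upper bounds of [13, 19] are stated as counts of arithmetic operations. We quote them only for comparison.

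### 2.3 Assumptions

**Assumption 1 (iteration has no shortcut).** There are no $c,\delta>0$ for which a randomized algorithm, given a Boolean circuit $C:\{0,1\}^N\to\{0,1\}^N$, a string $s_0$ and an integer $T$, computes the $T$th iterate $C^T(s_0)$ with probability $2/3$ in time $O(|C|^cT^{1-\delta})$.

Randomized SETH implies Assumption 1. Indeed, exhaustive search over $m$ Boolean variables consists of $2^m$ iterations of a circuit that updates a counter and a flag.

**Assumption 2 (cryptography).** The following exist, with security against circuits of size polynomial in the security parameter $\lambda$.

1. An *indistinguishability obfuscator*. This is a randomized polynomial-time map from circuits to equivalent circuits whose outputs on any two equivalent circuits of equal size are computationally indistinguishable.
2. An injective pseudorandom generator $\mathsf G:\{0,1\}^\lambda\to\{0,1\}^{2\lambda}$.

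Obfuscators can be built from well-studied hardness assumptions [17], and injective generators from any one-way permutation.

## 3 Anatomy of a running time lower bound

### 3.1 Verifiable lines

**Definition 2** (after [10]). A *line* consists of a length $T$, written in binary, a string $v_0$, and Boolean circuits $\mathsf S$ and $\mathsf V$. The strings $v_{t+1}=\mathsf S(t,v_t)$ must satisfy $\mathsf V(t,v_t)=1$ for $0\le t\le T$. A *solution* is a pair $(t,v)$ with $0\le t\le T$ and $\mathsf V(t,v)=1$, such that $t=T$ or $v\ne v_t$. To *solve* the line is to output a list of pairs containing a solution. We write $\ell$ for the size of the line's description.

**Proposition 1.** *Under Assumptions 1 and 2, there are no $c,\delta>0$ for which a randomized algorithm solves every line with probability $1/2$ in time $O(\ell^cT^{1-\delta})$.*

We prove this in Appendix A.

### 3.2 From circuits to local rules

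Fix a line and an integer $k\ge2$. Take a fan-in-two circuit that computes $(\mathsf V,\mathsf S)$, padded so that its number of gates $E\le\ell^{O(1)}$ is a power of two. Let $B$ be the least positive integer such that $B^k\ge TE$ and $4B$ is a power of $2^{12}$. Then $B\le2^{12}(TE)^{1/k}$.

From now on, $\mathrm{poly}$ denotes a quantity at most $C(B\ell)^c$. Here $C$ may depend on $k$ and $p$, but **the exponent $c$ does not depend on $k$**. Logarithmic space means $\log(\mathrm{poly})$ bits of workspace.

**Lemma 1.** *There is a set of* valid states *$a\in\{\pm1\}^n$, with $n=\mathrm{poly}$, each carrying a stamp $\tau(a)\in\{0,\dots,B^k\}$. Among them are states $a^{(0)},\dots,a^{(B^k)}$ with $\tau(a^{(t)})=t$, and the following hold.*

1. *Validity is decidable in logarithmic space. So is each bit of a map satisfying $\operatorname{next}(a^{(t)})=a^{(t+1)}$.*
2. *Call a valid state $a$* winning *if $\tau(a)=B^k$ or $a\neq a^{(\tau(a))}$. A solution of the line can be read off from any winning state.*

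*Proof.* A state is a tuple $(\tau,v,\alpha,\alpha')$ with $\tau\le B^k$. Write $\min\{\tau,TE\}=tE+g$ with $0\le g<E$. The state is valid if:

- $\alpha$ lists the gate values of the circuit on input $(t,v)$ and shows that $\mathsf V(t,v)=1$;
- $\alpha'$ lists the first $g$ gate values on input $(t+1,\mathsf S(t,v))$, followed by zeros.

Since $\mathsf S(t,v)$ appears in $\alpha$, both conditions can be checked one gate at a time. A valid state is determined by $(\tau,v)$, and we let $a^{(\tau)}$ be the one with $v=v_t$.

The map $\operatorname{next}$ increments the stamp and, if $\tau<TE$, evaluates one more gate of $\alpha'$. When this completes $\alpha'$, it replaces $(v,\alpha,\alpha')$ by $(\mathsf S(t,v),\alpha',0)$. Finally, the pair $(t,v)$ of a winning state is a solution. ∎

### 3.3 A lower bound strategy

Define the weights
$$H_j=(4B)^{j-k},\qquad j\in[k].$$
They satisfy $\sum_{j'<j}BH_{j'}\le H_j/3$ and $1/H_1\le T\cdot\mathrm{poly}$.

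**Observation 1.** *Let Assumptions 1 and 2 hold. Suppose that for every $k$ and every line we can compute, in time $\mathrm{poly}$, a function $f\in\mathcal F$ and a number $\epsilon\ge H_1^{1/\gamma}/\mathrm{poly}$. Suppose also that at every $\epsilon$-stationary point of $f$, one of a known list of coordinate blocks has a winning state as its sign pattern. Then $\gamma(\mathcal F)\ge\gamma$.*

*Proof.* An algorithm with exponent $\gamma'<\gamma$ would solve the line in time
$$\mathrm{poly}\cdot T^{\gamma'/\gamma}=O\big(\ell^{c}\,T^{\gamma'/\gamma+c/k}\big),$$
with $c$ independent of $k$. For large $k$ this contradicts Proposition 1. ∎

Our unscaled instances have $k$ levels of variables and the *layered* form
$$G(x)=\sum_{j=1}^kH_j\,G_j(x_j,x_{j+1},\dots,x_k).\tag{1}$$
A term never involves variables of a lower level than its own. This lets us scale each level separately.

**Observation 2.** *Let $q\in\{1,2,3\}$ and $R_j=H_j^{1/(q+1)}$, and put $f(y)=G(y_1/R_1,\dots,y_k/R_k)$.*

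1. *For $i\le q+1$ we have $\sup\|\nabla^if\|\le\sum_j\sup\|\nabla^iG_j\|$.*
2. *If the $G_j$ are polynomials of degree at most $q+1$, the sum of the absolute coefficients of $f$ is at most the total of those sums for the $G_j$.*
3. *If $\|\nabla f(y)\|\le\delta R_1^{\,q}$, then $\|\nabla_{x_j}G\|\le\delta H_j$ for all $j$ at the corresponding point.*

*Proof.* Parts 1 and 2 follow from $R_1\le\dots\le R_k=1$ and $H_jR_j^{-i}\le1$. For part 3,
$$\|\nabla_{x_j}G\|=R_j\|\nabla_{y_j}f\|\le\delta R_j^{q+1}=\delta H_j.\qquad∎$$

By our choice of $B$, each $R_j$ is a power of two.

## 4 Lower bounds for Lipschitz gradients and Hessians

Let $\Psi$ be the $C^3$ step function that equals $0$ for $x\le0$, equals $1$ for $x\ge1$, and has $\Psi'(x)=140x^3(1-x)^3$ in between. We build three bumps from it:
$$\begin{aligned}
\pi(x)&=\Psi(4x-2)-\Psi(4x-5)+\Psi(-4x-2)-\Psi(-4x-5),\\
\sigma(x)&=\Psi(4x-1)-\Psi(4x-6),\\
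\beta(x)&=\Psi(1+x/3)-\Psi(x/3).
\end{aligned}$$
All take values in $[0,1]$, and they have the following properties.

- The function $\pi$ equals $1$ within distance $1/4$ of $\{\pm1\}$ and vanishes at distance $1/2$ or more. Where nonzero, $\pi'(x)$ has the sign of $\operatorname{sign}(x)-x$.
- Wherever $\pi(x)>0$, we have $\sigma(x)=\mathbf 1\{x>0\}$.
- Where nonzero, $\beta'(x)$ has the sign of $-x$.

There are also rational constants $0<c_0\le1\le C_0$ such that
$$|\pi'|\ge c_0\,\pi(1-\pi),\qquad|\pi'|,|\beta'|\le C_0,\qquad|\beta'(x)|\ge c_0\ \text{ for }\tfrac14\le|x|\le\tfrac52.\tag{2}$$
The first inequality holds because $\Psi'/(\Psi(1-\Psi))$ is positive on $(0,1)$ and diverges at both ends.

Each level $j\in[k]$ has $B$ ordered *registers*, and register $r$ holds a vector $z_r\in\mathbb R^n$. We write $\mathbf z_j$ for the variables of level $j$, and $z$ for all variables. With $m=kB$, set
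$$\eta=\frac{c_0}{16C_0m},\qquad\theta=\frac{c_0\eta}{12C_0Bmn},\qquad\mu=\frac{c_0\theta}{50n}.$$

To *test register $r$ against time $t$*, toss independent coins with biases $\pi(z_{r,i})$, $i\in[n]$. The test passes if all coins show heads and $\operatorname{sign}(z_r)$ is a valid state with stamp $t$.

The *scan* starts with $a=a^{(0)}$ and $j=k$, and proceeds as follows.

1. Test the registers of level $j$ in order, each against time $\tau(a)+B^{j-1}$, until one fails. Whenever a register $r$ passes, collect the reward $H_j$ and set $a=\operatorname{sign}(z_r)$.
2. If all $B$ registers pass, stop. If $j<k$, the *target* is the register that failed at level $j+1$, and the *message* is $a$.
3. If a register fails and $j>1$, decrease $j$ by one and return to step 1.
4. If a register fails and $j=1$, stop. The target is this register, and the message is $\operatorname{next}(a)$.

A run that ends with a target $r$ of level $j$ and message $a^*$ also collects the bonus
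$$\frac{\eta H_j}{n}\sum_{i=1}^n\beta(z_{r,i}-a^*_i).$$
The rewards hold correct checkpoints in place, and the bonus draws the target toward the next checkpoint. Let $W$ be the total payoff of the scan. Our unscaled hard instance is the deterministic function
$$\bar f(z)=\frac\mu2\sum_{j=1}^kH_j\|\mathbf z_j\|^2-\mathbb E\,W.\tag{3}$$

### 4.1 Properties of the hard instance

We first show that $\bar f$ is smooth and has a short description.

A *coin program* is a directed acyclic graph with a start node. Each sink has a rational value in $[0,2B]$. Each other node has a heads edge, a tails edge, and a bias in $[0,1]$. The bias is a rational constant or a function of one coordinate of $z$. The *value* of the program is the expected value of the sink reached by tossing the coins.

A path visits each node at most once, so the value is multi-affine in the biases. Since it lies in $[0,2B]$,
$$\text{its partial derivatives of order } i \text{ in the biases are at most } 2^iB \text{ in magnitude.}\tag{4}$$

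**Lemma 2.** *We have $\mathbb EW=\sum_jH_j\varphi_j(z)$, where $\varphi_j$ is the value of a coin program that reads only levels $j,\dots,k$. Its biases are $\pi(x)$, $\sigma(x)$ and $\beta(x\pm1)$, and it can be constructed in time $\mathrm{poly}$. In particular, $\varphi_j$ is $C^3$ and its first three derivatives are bounded by $\mathrm{poly}$.*

*Proof.* Let $H_j\varphi_j$ be the expected payoff collected while the scan is at level $j$, including the bonus if it stops there. This payoff involves only levels $j,\dots,k$ and is at most $(B+4B\eta)H_j\le2BH_j$.

The scan needs to remember the current level, the number of passes at that level, the position of the last failure, and a pointer to the register holding $a$. The initial state $a^{(0)}$ is hard-wired.

To read a bit of $\operatorname{sign}(z_r)$, the scan tosses a coin with bias $\sigma(z_{r,i})$. It does so only after all the $\pi$-coins of $r$ have shown heads, so the reading is correct. By Lemma 1, tests and message bits take logarithmic space. The bonus is realized in expectation by counting heads among $n$ coins.

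The configurations of this procedure, with a step counter added, form the required graph. The derivative bounds follow from (4) and the chain rule. ∎

Thus $\bar f$ has the layered form (1). Its second property is that a small gradient exposes a solution.

**Lemma 3.** *Suppose that $|\partial_x\bar f(z)|\le\mu H_j$ for every $j$ and every coordinate $x$ of level $j$. Then $\operatorname{sign}(z_r)$ is a winning state for some register $r$.*

*Proof.* Suppose that no register holds a winning state. Then $a=a^{(\tau(a))}$ throughout every run, and the last register of level $k$ never passes. Hence every run has a target. Moreover,
$$\text{if the target was tested against time } t\text{, then the message is } a^{(t)}.\tag{5}$$
For a target of level $1$ this is the defining property of $\operatorname{next}$. For a target of level $j>1$, the $B$ passes at level $j-1$ advance the stamp by exactly $B^{j-1}$.

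*A formula for the gradient.* Fix a register $r$ of level $j$ and a coordinate $x=z_{r,i}$. Put $\Pi_r=\prod_{i'}\pi(z_{r,i'})$. Let $P_r$ be the probability that the scan tests $r$ against a time $t$ for which $\operatorname{sign}(z_r)=a^{(t)}$.

A run tests $r$ at most once, and does not use $z_r$ before that test. If the test fails, the payoff still to be collected is at most
$$\sum_{j'<j}BH_{j'}+\eta H_j\le H_j/2.$$
If it passes, that payoff, including the reward for this pass, lies between $H_j$ and $2BH_j$. Changes in the sign of $x$ do not matter, because $\Pi_r$ vanishes near $x=0$. Therefore
$$\frac{\partial_x\mathbb EW}{H_j}=\Gamma_r\,\partial_x\Pi_r+\frac\eta n\,\mathbb E\big[\mathbf 1\{r\text{ is the target}\}\,\beta'(x-a_i^*)\big],\qquad\frac{P_r}2\le\Gamma_r\le2BP_r.\tag{6}$$

*Step 1: all coordinates are bounded.* If $|x|\ge3/2$, the first term of (6) vanishes and the second is zero or has the sign of $-x$. Then $|\partial_x\bar f|\ge\frac32\mu H_j$, contrary to the hypothesis. So every coordinate satisfies
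$$|x|<\tfrac32\qquad\text{and}\qquad|\partial_x\mathbb EW|\le3\mu H_j.\tag{7}$$

*Step 2: one run carries almost all the probability.* Let the *main run* take the likelier outcome of every test, with ties broken arbitrarily. We claim that at each of its tests, the other outcome has probability at most $\theta$.

Consider the first test that violates the claim, say of register $r$ against time $t$. The scan follows the main run up to this test with probability at least $1-m\theta\ge1/2$. The test can pass, so $\operatorname{sign}(z_r)=a^{(t)}$ and $\theta<\Pi_r<1-\theta$. In particular $\Gamma_r\ge1/4$.

Some coordinate $x=z_{r,i}$ has $1-\pi(x)\ge(1-\Pi_r)/n$. By (2),
$$|\partial_x\Pi_r|=\Pi_r\frac{|\pi'(x)|}{\pi(x)}\ge\frac{c_0\Pi_r(1-\Pi_r)}n\ge\frac{c_0\theta}{2n}.$$
This derivative has the sign of $a_i^{(t)}-x$. By (5), runs that follow the main run up to $r$ contribute to the second term of (6) with the same sign, or contribute zero. The other runs have total probability at most $m\theta$. Hence
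$$\frac{|\partial_x\mathbb EW|}{H_j}\ge\frac{c_0\theta}{8n}-\frac{\eta C_0m\theta}{n}=\frac{c_0\theta}{16n}>3\mu.$$
This contradicts (7) and proves the claim. The main run thus has probability at least $1-m\theta$.

*Step 3: the target of the main run has a large gradient.* Let $r$ be this target, tested against time $t$. The test failed on the main run, so it does not pass with certainty. Some coordinate $x=z_{r,i}$ therefore has $|x-a_i^{(t)}|>1/4$.

By (7) we also have $|x-a_i^{(t)}|<5/2$. By (2) and (5), the main run contributes at least $c_0\eta/(2n)$ in magnitude to the second term of (6), with the sign of $a_i^{(t)}-x$. The other runs contribute at most $C_0m\theta$ in magnitude.

If $\operatorname{sign}(z_r)=a^{(t)}$, the first term of (6) is zero or has that same sign. Otherwise only runs that leave the main run count toward $P_r$, and the first term is at most $2BC_0m\theta$ in magnitude. In both cases,
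$$\frac{|\partial_x\mathbb EW|}{H_j}\ge\frac{c_0\eta}{2n}-3BC_0m\theta=\frac{c_0\eta}{4n}>3\mu,$$
which again contradicts (7). ∎

### 4.2 Lower bounds for $p=1$ and $p=2$

**Theorem 1.** *Under Assumptions 1 and 2,*
$$\gamma(\mathcal F_{1:1})\ge2\qquad\text{and}\qquad\gamma(\mathcal F_{1:2})\ge\tfrac32.$$

*Proof.* Let $p\in\{1,2\}$ and scale $\bar f$ as in Observation 2 with $q=p$. By Lemma 2, the resulting function has derivatives of orders $2,\dots,p+1$ bounded by $\mathrm{poly}$. Its initial gap is at most $4B$. After division by some $A=\mathrm{poly}$, it satisfies the bounds in Definition 1.

The function is explicit and has size $\mathrm{poly}$. Indeed, a coin program and its derivatives can be evaluated node by node, starting from the sinks. The function $\Psi$ and its first three derivatives are polynomials in $\min\{1,\max\{0,x\}\}$.

Take $\epsilon=\mu H_1^{p/(p+1)}/A$. By Observation 2 and Lemma 3, every $\epsilon$-stationary point has a register whose sign pattern is a winning state. Observation 1 completes the proof. ∎

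Given the cryptographic assumption, improving on gradient descent is exactly as hard as speeding up arbitrary iterations.

**Corollary 1.** *Under Assumption 2, we have $\gamma(\mathcal F_{1:1})=2$ if and only if Assumption 1 holds.*

*Proof.* Consider the map that fixes $x$ if $\|\nabla f(x)\|\le\epsilon$, and otherwise rounds $x-\nabla f(x)$ to a grid with error at most $\epsilon/2$. Start it at the origin. Each move decreases $f$ by at least $3\epsilon^2/8$. Each move also has length at most $2$, since $\|\nabla f\|^2\le2(f-\inf f)\le2$ along the trajectory.

So $\lceil3\epsilon^{-2}\rceil$ iterations of a Boolean circuit of size polynomial in $|f|$ and $\log(1/\epsilon)$ find an $\epsilon$-stationary point. Hence $\gamma(\mathcal F_{1:1})\le2$, and the inequality is strict if Assumption 1 fails. Theorem 1 gives the other direction. ∎

## 5 Lower bounds for quartic polynomials and higher smoothness

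Scaling alone cannot beat the oracle exponent: a narrow bump has large derivatives of high order. We therefore remove the bumps, replacing them by a polynomial in additional variables.

### 5.1 Rational coins and linear systems

Call a coin program *rational* if each bias is a constant or has the form $1/(1+\chi^2)$, where $\chi=x$ or $\chi=x-1$ for a coordinate $x$.

**Lemma 4.** *For each $j$ we can construct in time $\mathrm{poly}$ a rational coin program, reading only levels $j,\dots,k$, whose value $\tilde\varphi_j$ satisfies*
$$|\partial_x\tilde\varphi_j(z)-\partial_x\varphi_j(z)|\le\mu/8$$
*for all $z$ and all coordinates $x$.*

*Proof.* Let $h$ be one of the biases in Lemma 2. It is supported in $[-4,4]$. Put
$$s(x)=\frac1{1+x^2},\qquad t(x)=\frac1{1+(x-1)^2},$$
and define on $[0,1]^2$
$$g(s,t)=h\Big(\frac12+\frac1{2s}-\frac1{2t}\Big)\,\Psi(60s-1)\,\Psi(60t-1),$$
with $g=0$ when $st=0$. This function is $C^3$ and takes values in $[0,1]$. It satisfies $g(s(x),t(x))=h(x)$ for all real $x$, because $s(x),t(x)\ge1/26$ when $|x|\le4$.

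Toss $N$ coins of bias $s$ and $N$ coins of bias $t$, obtaining $X$ and $Y$ heads. Then declare heads with probability $g(X/N,Y/N)$, which is rational. This takes $O(N^3)$ nodes. Its overall bias is the Bernstein polynomial $\mathbb E\,g(X/N,Y/N)$, which is within $O(N^{-1/2})$ of $g(s,t)$. The derivative of this polynomial in $s$ is
$$N\,\mathbb E\Big[g\Big(\frac{X'+1}N,\frac YN\Big)-g\Big(\frac{X'}N,\frac YN\Big)\Big],\qquad X'\sim\mathrm{Bin}(N-1,s).$$
Since $\nabla g$ is Lipschitz, this is within $O(N^{-1/2})$ of $\partial_sg$. The same holds for $t$. As $|s'|,|t'|\le1$, we have approximated $h$ and $h'$ uniformly on $\mathbb R$ to within $O(N^{-1/2})$.

Substitute such a gadget for each of the $S$ coins of the program for $\varphi_j$. By (4), each partial derivative of the value changes by $O(BS^2N^{-1/2})$. So $N=\mathrm{poly}$ suffices. ∎

**Lemma 5.** *We can construct in time $\mathrm{poly}$ a square matrix $M_j(z)$, affine in the variables of levels $j,\dots,k$, a vector $b_j$ and a standard basis vector $e_j$ such that*
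$$\tilde\varphi_j(z)=\langle e_j,M_j(z)^{-1}b_j\rangle.$$
*There is an integer $\kappa=\mathrm{poly}$ that bounds $\|b_j\|$, $\|M_j(0)\|$, every $\|\partial_xM_j\|$, and $\|M_j(z)^{-1}\|$ for all real $z$.*

*Proof.* Give each node $\nu$ of the rational program an unknown $w_\nu$. Write $\nu_1$ and $\nu_0$ for its heads and tails successors. At a sink, the equation sets $w_\nu$ equal to the value of the sink. At a node of constant bias $\lambda$, it reads $w_\nu-\lambda w_{\nu_1}-(1-\lambda)w_{\nu_0}=0$. At a node of bias $1/(1+\chi^2)$, add an unknown $w'_\nu$ and impose
$$w_\nu+\chi w_\nu'-w_{\nu_1}=0,\qquad w'_\nu-\chi(w_\nu-w_{\nu_0})=0.$$
These equations define the system $M_j(z)w=b_j$.

With arbitrary right-hand sides $\delta_\nu,\delta_\nu'$, the last two equations have the unique solution
$$w_\nu=\frac{w_{\nu_1}+\chi^2w_{\nu_0}+\delta_\nu-\chi\delta'_\nu}{1+\chi^2},\qquad
w'_\nu=\frac{\chi(w_{\nu_1}-w_{\nu_0}+\delta_\nu)+\delta'_\nu}{1+\chi^2}.$$
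So $M_j(z)w=\delta$ can be solved uniquely from the sinks upward, for every $\delta$. When $\delta=b_j$, the unknown $w_\nu$ is the expected value of the program started at $\nu$. We let $e_j$ select the start node.

For general $\delta$, the unknown $w_\nu$ at a non-sink is a convex combination of $w_{\nu_0}$ and $w_{\nu_1}$, plus an error of at most $|\delta_\nu|+|\delta'_\nu|$. Hence $|w_\nu|\le\|\delta\|_1$ and $|w'_\nu|\le2\|\delta\|_1$, whatever $z$ is. The bounds follow. ∎

### 5.2 A quartic hard instance

Set $K=120\kappa^6/\mu$ and define
$$Q_j(z,w)=\frac K2\|M_j(z)w-b_j\|^2+\frac1{2K}\big(K-\langle e_j,w\rangle\big)^2.$$
This is a weighted sum of squares of bi-affine functions. When it is nearly stationary in $w$, its gradient in $z$ is close to that of $-\tilde\varphi_j$.

**Lemma 6.** *The following hold for all $z$ and $w$.*

1. *If $\|\nabla_wQ_j\|\le1/K$, then every coordinate $x$ of $z$ satisfies $|\partial_xQ_j|\le9\kappa^4$ and $|\partial_xQ_j+\partial_x\tilde\varphi_j|\le\mu/8$.*
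2. *If $\|w\|\ge2\kappa^2$, then $\langle\nabla_wQ_j,w\rangle\ge\|w\|$.*

*Proof.* Drop the index $j$. Put $r=Mw-b$ and $\xi=\nabla_wQ-\langle e,w\rangle e/K$. Then
$$Kr=M^{-\top}(e+\xi),\qquad w=M^{-1}(b+r).$$

In part 1 we have $\|\xi\|\le(1+\|w\|)/K$. Since $K\ge2\kappa^2\ge2$,
$$\|w\|\le\kappa^2+\frac{\kappa^2}{K}(1+\|\xi\|)\le\kappa^2+\frac34+\frac{\|w\|}4.$$
Thus $\|w\|\le3\kappa^2$, which gives $\|\xi\|\le4\kappa^2/K\le2$ and $\|Kr\|\le3\kappa$.

Write $M_x=\partial_xM$. Then $\partial_xQ=\langle Kr,M_xw\rangle$ is at most $9\kappa^4$ in magnitude. Also $\partial_x\tilde\varphi=-\langle M^{-\top}e,M_xM^{-1}b\rangle$, so
$$|\partial_xQ+\partial_x\tilde\varphi|=\big|\langle M^{-\top}\xi,M_xw\rangle+\langle M^{-\top}e,M_xM^{-1}r\rangle\big|\le\frac{15\kappa^6}K=\frac\mu8.$$

In part 2 we have $\|Mw\|\ge\|w\|/\kappa\ge2\kappa$. Hence
$$\langle\nabla_wQ,w\rangle\ge K\|Mw\|\big(\|Mw\|-\kappa\big)-\|w\|\ge(K-1)\|w\|\ge\|w\|.\qquad∎$$

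Attach a vector $\mathbf w_j$ to level $j$, and consider the layered quartic
$$G(z,w)=\sum_{j=1}^kH_j\Big[Q_j(z,\mathbf w_j)+\frac\mu2\|\mathbf z_j\|^2\Big].$$
Scale it as in Observation 2 with $q=3$. That is, let $R_j=H_j^{1/4}$, $y_j=R_j\mathbf z_j$ and $u_j=R_j\mathbf w_j$. Writing $P_j(y,u_j)=H_jQ_j(z,\mathbf w_j)$, we obtain
$$P(y,u)=\sum_{j=1}^k\Big[P_j(y,u_j)+\frac\mu2R_j^2\|y_j\|^2\Big].\tag{8}$$
The absolute coefficients of $P$, and of each $P_j$, sum to at most $\mathrm{poly}$. Put $\epsilon_0=R_1^3/K=H_1^{3/4}/K$.

**Lemma 7.** *At every $\epsilon_0$-stationary point of $P$, the sign pattern of some register is a winning state.*

*Proof.* By Observation 2, the gradient of $G$ in $(\mathbf z_j,\mathbf w_j)$ has norm at most $H_j/K$. So $\|\nabla_{\mathbf w_j}Q_j\|\le1/K$ for every $j$.

A coordinate $x$ of $\mathbf z_j$ enters only the terms of index $j'\le j$. Lemmas 4 and 6 therefore give
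$$|\partial_x\bar f(z)|\le|\partial_xG|+\sum_{j'\le j}H_{j'}\,|\partial_xQ_{j'}+\partial_x\varphi_{j'}|\le\frac{H_j}K+2H_j\cdot\frac\mu4\le\mu H_j.$$
Now apply Lemma 3. ∎

### 5.3 Handling unbounded derivatives

The Hessian of a quartic is unbounded. To obtain a member of $\mathcal F_{1:p}$, we modify $P$ far from its stationary points.

**Lemma 8.** *For every $p\ge3$ we can construct in time $\mathrm{poly}$ an explicit function $\hat P\ge0$ such that $\hat P(0)$ and the derivatives of $\hat P$ of orders $2,\dots,p+1$ are bounded by $\mathrm{poly}$. Every $\epsilon_0$-stationary point of $\hat P$ is an $\epsilon_0$-stationary point of $P$.*

*Proof.* Let $D=20\kappa^4/\mu$. Rescale two fixed piecewise polynomial $C^{p+1}$ cutoffs to obtain the following functions.

- The function $\rho:\mathbb R\to\mathbb R$ is the identity on $[-D,D]$, has $0\le\rho'\le1$, and has $\rho'=0$ outside $[-2D,2D]$. We apply it coordinatewise.
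- The function $\zeta(u)$ is a non-increasing function of $\|u\|^2$. It equals $1$ for $\|u\|\le D$ and $0$ for $\|u\|\ge2D$.

Choose $\Lambda\ge1$, with $\Lambda=\mathrm{poly}$, so that $P_j(\rho(y),u_j)\le\Lambda\|u_j\|^2$ whenever $D\le\|u_j\|\le2D$. Define
$$\hat P(y,u)=\sum_j\Big[\zeta(u_j)P_j(\rho(y),u_j)+\big(1-\zeta(u_j)\big)\Lambda\|u_j\|^2+\frac\mu2R_j^2\|y_j\|^2\Big].$$
Each $P_j$ now matters only at arguments whose entries are at most $2D$ in magnitude. This gives the stated bounds.

Let $(y,u)$ be $\epsilon_0$-stationary for $\hat P$, and suppose that $\|u_j\|\ge D$. Then $\|\mathbf w_j\|\ge2\kappa^2$. By Lemma 6.2, the radial derivative of $P_j$ in $u_j$ is at least $R_j^3$. The same is true for $\Lambda\|u_j\|^2$. By the choice of $\Lambda$, differentiating $\zeta$ adds a non-negative amount. The radial derivative of $\hat P$ thus exceeds $\epsilon_0$, a contradiction.

So $\|u_j\|<D$ for all $j$. The hypothesis of Lemma 6.1 then holds for every $Q_j$, at the point corresponding to $(\rho(y),u_j)$. If some coordinate of $y_j$ had magnitude at least $D$, the derivative of $\hat P$ in that coordinate would have magnitude at least
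$$\mu R_j^2D-\frac{9\kappa^4}{R_j}\sum_{j'\le j}H_{j'}\ \ge\ R_j^3\big(\mu D-18\kappa^4\big)>\epsilon_0.$$
Hence $(y,u)$ lies in an open set on which $\hat P=P$. ∎

### 5.4 Final lower bounds

**Theorem 2.** *Under Assumptions 1 and 2,*
$$\gamma(\mathcal Q)\ge\tfrac43\qquad\text{and}\qquad\gamma(\mathcal F_{1:p})\ge\tfrac43\quad\text{for every }p\ge3.$$

*Proof.* For a suitable $A=\mathrm{poly}$, we have $P/A\in\mathcal Q$ and $\hat P/A\in\mathcal F_{1:p}$. Take $\epsilon=\epsilon_0/A\ge H_1^{3/4}/\mathrm{poly}$. By Lemmas 7 and 8, every $\epsilon$-stationary point of either function has a register whose sign pattern is a winning state. Observation 1 applies with $\gamma=4/3$. ∎

The proof shows why the exponent stops at $4/3$. The squared residual of a bi-affine equation has degree four. Such residuals can carry out a computation at spatial scale $R$, with amplitude $R^4$ and gradients of size $R^3$, while all derivatives above fourth order vanish. At $R=\epsilon^{1/3}$, each step of the computation uses only about $\epsilon^{4/3}$ of the initial gap.

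## 6 Conclusion

Under Assumptions 1 and 2, the time exponent for finding stationary points is at least $\max\{(p+1)/p,\,4/3\}$, and known methods attain this value. The oracle bounds of [8] thus predict running time correctly for $p\le3$ and underestimate it for $p\ge4$.

Two questions remain. Our measure ignores polynomial factors in the input size, so it does not address the trade-off between cheap first-order steps and expensive second-order ones. It would also be valuable to replace obfuscation by a weaker assumption. Any other proof of the conclusion of Proposition 1 would give Theorems 1 and 2 unchanged.

## Appendix A. Proof of Proposition 1

We authenticate the successive states of an iteration inside an obfuscated circuit, in the spirit of [5, 18]. The analysis combines the punctured programming technique [20] with reversible pebbling [3].

A pseudorandom generator yields a *puncturable pseudorandom function* $F$ with $\lambda$-bit outputs [6]. This means that for any fixed input $x^*$, the key of $F$ can be converted into a punctured key that evaluates $F$ at all other inputs. Given the punctured key, $F(x^*)$ is indistinguishable from a uniform string.

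Suppose that an algorithm solves lines in time $O(\ell^cT^{1-\delta})$, where we may take $c\ge1$ and $\delta<1$. Let $(C,s_0,T)$ be an instance of the problem in Assumption 1, and write $s_t=C^t(s_0)\in\{0,1\}^N$. For a constant $\vartheta>0$ chosen below, set
$$\lambda=|C|+\lceil\log_2T\rceil+\lceil T^\vartheta\rceil.$$
Then $T$ is polynomial in $\lambda$.

**The line.** Draw a key for $F$. Labels have the form $v=(s,\xi_1,\dots,\xi_N)$. Let $\mathsf D$ be the circuit that accepts $(t,v)$ exactly when $t\le T$ and
$$\xi_i=F(t,i,s[i])\quad\text{for all }i\in[N].$$
If it accepts and $t<T$, it also outputs $s'=C(s)$ together with the tags $F(t+1,i,s'[i])$.

Let $v_0$ consist of $s_0$ and its tags for time $0$. Let $\mathsf V$ and $\mathsf S$ be the two outputs of an obfuscation of $\mathsf D$. Before obfuscating, we pad $\mathsf D$ to the size of the largest circuit used below. The resulting line can be generated in time $O(\lambda^{c_1})$, with $c_1$ independent of $\vartheta$.

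Call an accepted pair $(t,v)$ a *forgery* if $s\ne s_t$. Every solution is either a forgery or contains $s_T$. We show that the algorithm outputs a forgery with negligible probability.

**One pebbling move.** For a set $X$ of $O(\log T)$ times, let $\mathsf D_X$ be $\mathsf D$ modified to reject all inputs with $t\in X$ and $s\ne s_t$. We claim that if $t=0$ or $t-1\in X$, then the obfuscations of $\mathsf D_X$ and $\mathsf D_{X\cup\{t\}}$ are indistinguishable, even given $v_0$.

Fix $i$ and let $x^*=(t,i,1-s_t[i])$. The string $v_0$ does not use the tag $F(x^*)$. Nor does any output of $\mathsf D_X$, because at time $t-1$ the circuit accepts only the state $s_{t-1}$. So this tag is used only in the test $\xi_i=F(x^*)$. Make three changes.

1. Puncture the key at $x^*$, and replace the test by $\mathsf G(\xi_i)=Y$, with $Y=\mathsf G(F(x^*))$ hard-wired. Since $\mathsf G$ is injective, the circuit computes the same function, and the obfuscations are indistinguishable.
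2. Replace $F(x^*)$ by a uniform string. This is indistinguishable by the security of the punctured key.
3. Replace $Y$ by a uniform $2\lambda$-bit string. This is indistinguishable by the security of $\mathsf G$.

Except with probability $2^{-\lambda}$, the string $Y$ is now outside the range of $\mathsf G$. The circuit is then equivalent to one that uses the full key and rejects, at time $t$, every state whose $i$th bit is wrong. Repeating the argument for $i=1,\dots,N$ proves the claim.

**No forgeries.** Regard $X$ as a set of pebbles, with a permanent pebble at position $-1$. By the claim, we may add or remove a pebble whenever the preceding position is pebbled.

Consider an interval whose near end is pebbled and whose interior is empty. To toggle its far end, recursively toggle the midpoint, then the far end, then the midpoint again. This places a pebble on any given $t^*\le T$ using $O(\log T)$ pebbles at a time and $O(T^{\log_23})$ moves.

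The number of moves is polynomial in $\lambda$. The real line is therefore indistinguishable from one that has no forgery at time $t^*$. A circuit of size polynomial in $\lambda$, with $s_{t^*}$ hard-wired, can run the algorithm and check its output for such a forgery. So the algorithm finds one with negligible probability. Security against circuits makes this bound uniform over instances and over $t^*$. A union bound over the $T+1$ times shows that the probability of any forgery is negligible.

**Conclusion.** Run the algorithm three times on the line, and return the state in an accepted pair of time $T$, if there is one. The answer is $s_T$ with probability at least $7/8-o(1)$. Taking $\vartheta=\delta/(2cc_1)$, the total time is
$$O\big(\lambda^{cc_1}T^{1-\delta}\big)=O\big(|C|^{cc_1}T^{1-\delta/2}\big).$$
This contradicts Assumption 1. ∎
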